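\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Da}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\pc}{\bar{p}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dil}{\mathrm{dil}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\w}{\omega}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
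\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title[Endpoint local smoothing on manifolds]{Endpoint local smoothing and Hardy spaces for Fourier integral operators on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the $\veps$ loss from the local smoothing estimates of Liu, Rozendaal, Song and Yan for wave equations on compact manifolds of dimension $n\geq2$. This is done for every $2<p<\infty$ except $p=2(n+1)/(n-1)$, where the lossless estimate fails on the flat torus. As a consequence, we obtain the endpoint Sobolev estimate, with a gain of exactly $1/p$ derivatives, for all $n\geq2$ and $p>2(n+1)/(n-1)$. In this range the results hold for all Fourier integral operators with cinematic curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this article is local smoothing at the endpoint regularity, for wave equations on compact manifolds and for Fourier integral operators.

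\subsection{Setting}

On a compact Riemannian manifold $(M,g)$ of dimension $n\geq2$, let $u$ solve
\begin{equation}\label{eq:Cauchy}
\begin{cases}(\partial_{t}^{2}-\Delta_{g})u(x,t)=0,\\
u(x,0)=u_{0}(x),\ \partial_{t}u(x,0)=u_{1}(x).
\end{cases}
\end{equation}
For $2<p<\infty$, the relevant exponents are
\[
s(p):=\frac{n-1}{2}\Big(\frac12-\frac1p\Big),\qquad s_{*}(p):=\max\Big(0,s(p)-\frac1p\Big),\qquad \pc:=\frac{2(n+1)}{n-1}.
\]
Note that $s_{*}(p)=0$ precisely when $p\leq\pc$. At a fixed time, $u$ loses $2s(p)$ derivatives in $L^{p}$, by \cite{SeSoSt91}. Sogge \cite{Sogge91} found that part of this loss is recovered by integrating in time, and that the gain cannot exceed $1/p$. Beltran, Hickman and Sogge \cite{BHS} obtained every gain below $1/p$ for $p\geq\pc$, using the decoupling theorem of Bourgain and Demeter \cite{BD15}.

Liu, Rozendaal, Song and Yan \cite{LRSY} enlarged the class of initial data, as Rozendaal \cite{Rozendaal22} had done on $\Rn$. They carried the Hardy spaces for Fourier integral operators of \cite{Smith98,HPR} over to manifolds. These spaces satisfy
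\begin{equation}\label{eq:Sobolev}
W^{s+s(p),p}(M)\subseteq\HT^{s,p}_{FIO}(M)\subseteq W^{s-s(p),p}(M).
\end{equation}
Their main result \cite[Theorem 1.1]{LRSY} is the inequality
\begin{equation}\label{eq:LRSY}
\|u\|_{L^{p}(M\times[-t_{0},t_{0}])}\leq C\big(\|u_{0}\|_{\HT^{s_{*}(p)+\veps,p}_{FIO}(M)}+\|u_{1}\|_{\HT^{s_{*}(p)-1+\veps,p}_{FIO}(M)}\big)
\end{equation}
for $2<p<\infty$ and $\veps,t_{0}>0$. (Our $s_{*}(p)$ is their $d(p)-s(p)$.) They proved that \eqref{eq:LRSY} is false for $\veps<0$, and they left open whether it holds with $\veps=0$ for any $p$.

\subsection{Local smoothing for wave equations}

Our main result answers this question.

\begin{theorem}\label{thm:wave}
Let $p\in(2,\infty)\setminus\{\pc\}$ and $t_{0}>0$. Then there is a $C\geq0$ such that the solution to \eqref{eq:Cauchy} satisfies
\[
\|u\|_{L^{p}(M\times[-t_{0},t_{0}])}\leq C\big(\|u_{0}\|_{\HT^{s_{*}(p),p}_{FIO}(M)}+\|u_{1}\|_{\HT^{s_{*}(p)-1,p}_{FIO}(M)}\big)
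\]
whenever the right-hand side is finite.
\end{theorem}

The exponent $\pc$ has to be excluded in every dimension, by Proposition \ref{prop:torus}. Combining Theorem \ref{thm:wave} with \eqref{eq:Sobolev}, one obtains the full gain of $1/p$ derivatives in the classical Sobolev scale.

\begin{corollary}\label{cor:Sobolev}
Let $p\in(\pc,\infty)$ and $t_{0}>0$. Then there is a $C\geq0$ such that
\[
\|u\|_{L^{p}(M\times[-t_{0},t_{0}])}\leq C\big(\|u_{0}\|_{W^{2s(p)-1/p,p}(M)}+\|u_{1}\|_{W^{2s(p)-1/p-1,p}(M)}\big).
\]
\end{corollary}

This inequality was known for $n\geq4$ and $p>2(n-1)/(n-3)$. It is due in that range to Heo, Nazarov and Seeger \cite{HNS} on $\Rn$, and to Lee and Seeger \cite{LS} on manifolds. Whether it holds for any $p$ when $n=2$ or $n=3$ is recorded as an open problem in \cite[Section 1.1]{GHLW}.

Much recent work has extended the range of $p$ for which every gain \emph{below} $1/p$ is attained. See \cite{GWZ,GLMX} for $n=2$, and \cite{GHLW,WangDensity} for manifolds of higher dimension. On $\Rn$, the local smoothing conjecture was proved in \cite{OpenAI} (see the exposition \cite{WangExp}), with a logarithmic loss on each dyadic annulus at $p=2n/(n-1)$. These results reach exponents that Corollary \ref{cor:Sobolev} does not cover, but they do not give the endpoint regularity. Nor do they imply Theorem \ref{thm:wave}, since the embeddings in \eqref{eq:Sobolev} are sharp. Local smoothing in the Hardy spaces for rough metrics is studied in \cite{RS}.

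\subsection{Local smoothing for Fourier integral operators}

Theorem \ref{thm:wave} follows from the next result, which removes the $\veps$ from \cite[Theorems 1.3 and 5.7]{LRSY}. Here $M$ and $N$ are complete Riemannian manifolds with bounded geometry, of dimensions $n$ and $n+1$. A canonical relation $\Ca$ satisfying the cinematic curvature condition determines cones in the fibers of $T^{*}N$ with $n-1$ nonzero principal curvatures. We call $\Ca$ \emph{definite} if at each point these curvatures have the same sign.

\begin{theorem}\label{thm:FIO}
Let $m,s\in\R$, and let $T\in I^{m-1/4}(M,N;\Ca)$ be compactly supported, where $\Ca$ satisfies the cinematic curvature condition. Suppose that either $\pc<p<\infty$, or $2<p<\pc$ and $\Ca$ is definite. Then
\[
T:\HT^{s+m+s_{*}(p),p}_{FIO}(M)\to W^{s,p}(N)
\]
is bounded.
\end{theorem}

In particular, all such operators gain exactly $1/p$ derivatives in the Sobolev scale if $p>\pc$. For odd $n$ this is false when $p<\pc$, by \cite[Proposition 1.3]{BHS}. We make no claim about indefinite $\Ca$ for $p<\pc$.

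\subsection{Decoupling without loss}

On a dyadic frequency shell, Theorem \ref{thm:FIO} amounts to an $\ell^{p}$ decoupling inequality for variable-coefficient cones with no $\veps$ loss. The closest results that we know of concern the parabola in the plane. Du \cite{Du} proved lossless $\ell^{2}$ decoupling for $2\leq p<6$, after the discrete case was treated in \cite{DFGGL}. We do not use those results. Our only deep input is the Bourgain--Demeter theorem for quadratic cones, and the two ranges of $p$ require different arguments.

For $p<\pc$ we show that the decoupling constant improves itself. The first ingredient is a form of the refined decoupling inequality of \cite{GIOW}; see \cite{CLPY} for another weighted formulation. It reduces matters to a square function. We estimate the latter by the high--low method of \cite{GMW}, with a gain that comes from a velocity averaging argument as in \cite{GLPS}.

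For $p>\pc$ we consider the set where the wave is within a factor $K$ of its largest possible size. Decoupling is used only on the first and last $O(\log K)$ dyadic angular scales, at a cost of $K^{\veps}$. At the scales in between, the wave is sparse in phase space. We show that a sparse wave splits into almost orthogonal parts, each of which can focus only during one short time interval. This is the main new step. It allows us to cross all the intermediate scales with a bounded total loss. The splitting is in the spirit of the decomposition of planar null sets in \cite{ACP}, but it takes place in the Heisenberg group (see \cite{Galanos} for a related Kakeya inequality). Its proof borrows from \cite{Guth} the idea of treating nearly parallel objects as parallel over a short range of scales. The iteration is modelled on the pruning in \cite{GMW}, and we average over grids as in \cite{NTV}. The dyadic frequencies are summed using the sharp function, as in \cite{HNS,LS}.

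\subsection{Organization}

Section \ref{sec:model} introduces a model operator and states the estimates for it. These are proved for $p<\pc$ in Section \ref{sec:sub}. Section \ref{sec:split} contains the splitting lemma, which is applied to the case $p>\pc$ in Section \ref{sec:super}. Theorems \ref{thm:wave} and \ref{thm:FIO} are deduced in Section \ref{sec:localsmooth}, and Section \ref{sec:sharp} deals with $p=\pc$.

\subsection{Notation and terminology}

We follow \cite{LRSY} for function spaces and Fourier integral operators. We set $d:=n-1$, so that
\begin{equation}\label{eq:numerology}
d\pc/2=d+2.
\end{equation}
In Sections \ref{sec:model}--\ref{sec:super}, $|\cdot|$ is the maximum norm on vectors. The \emph{spectrum} of a function is the support of its Fourier transform, and $(P_{j})_{j\in\Z}$ are Littlewood--Paley projections. We write $\Omega:=[-\frac12,\frac12)^{d}$. For dyadic $r\leq1$, $\Da_{r}$ is the partition of $\Omega$ into cubes of side $r$. Averages are denoted by $\fint$, and $a_{+}:=\max(a,0)$. The letters $c$ and $C$ stand for positive constants which may change from line to line.

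\section{A model operator}\label{sec:model}

In this section we introduce a Radon transform on the space of one-jets and collect its basic properties.

\subsection{Definitions}

Write $z=(x,t)=(x_{0},x',t)\in\R\times\R^{d}\times\R$. Let $H$ be a diagonal $d\times d$ matrix with entries $\pm1$. We consider phases
\begin{equation}\label{eq:phase}
\phi(z,\w)=x_{0}+x'\cdot\w+\tfrac{t}{2}H\w\cdot\w+\veps_{0}\phi_{1}(z,\w),
\end{equation}
where $\phi_{1}$ is real-valued and lies in a fixed bounded subset $\mathcal{B}$ of $C^{\infty}_{b}(\R^{n+1}\times\R^{d})$. Only $|\w|\leq10$ will be relevant. Implicit constants may depend on $n$, $p$, $\mathcal{B}$ and the constant $A$ below. The number $\veps_{0}>0$ is always small in terms of these data, and the constants do not grow as $\veps_{0}$ decreases.

Let $\J:=\R^{d}\times\Rn$, with points $(\w,w)$, where $w=(y,v)\in\R\times\R^{d}$. Set
\[
w_{\w}(z):=(\phi(z,\w),\partial_{\w}\phi(z,\w)),\qquad \ka_{\w}(z):=(w_{\w}(z),t).
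\]
The map $\ka_{\w}$ is a small perturbation of a linear map of determinant one. Hence it is a diffeomorphism of $\R^{n+1}$, and the derivatives of positive order of $\ka_{\w}^{\pm1}$ are bounded. For $(w,t)=\ka_{\w}(z)$, define $\psi$ by
\[
\phi(z,\w+h)=y+v\cdot h+\psi(\w,w,t,h).
\]
Then $\psi=\frac t2Hh\cdot h+\veps_{0}\psi_{1}$, where $\psi_{1}$ vanishes to second order at $h=0$ and has bounded derivatives in $(w,t,h)$ for bounded $h$. With $S_{h}(y,v):=(y+v\cdot h,v)$ and $\Psi:=(\psi,\partial_{h}\psi)$, we have
\begin{equation}\label{eq:transition}
\begin{gathered}
w_{\w+h}(z)=S_{h}w+\Psi(\w,w,t,h),\\
|\partial_{w,t}\psi|\lesssim|h|^{2},\qquad|\partial_{w,t}\partial_{h}\psi|\lesssim|h|.
\end{gathered}
\end{equation}

Let $(\rho,\xi,\theta)$ be dual to $(y,v,t)$. For $\la,\delta>0$, let $\G(\la,\delta)$ consist of the Borel functions $G$ on $\J$ which vanish for $|\w|>3$ and for which each $G(\w,\cdot)$ has spectrum in
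\[
\{(\rho,\xi)\mid\la/A\leq\rho\leq A\la,\ |\xi|\leq\delta\rho\}.
\]
The class $\G^{+}(\la,\delta)$ of functions $G(\w,w,t)$ is defined likewise, with the additional condition $|\theta|\leq\delta^{2}\rho$. The constant $A\geq4$ will be enlarged a bounded number of times, and we omit it from the notation. For example, there is a Fourier multiplier $\Pi^{\la,\delta}$ in $w$, with kernel uniformly in $L^{1}$, which is the identity on $\G(\la,\delta/2)$ and takes values in $\G(\la,\delta)$. We fix a Schwartz function $\beta\geq0$ on $\R$ with $\beta\geq1$ on $[-1,1]$ and with small spectrum. Then $\beta(\la\delta^{2}(t-t'))G\in\G^{+}(\la,\delta)$ for all $G\in\G(\la,\delta)$ and $t'\in\R$.

For $G$ in either class and $\tau\subseteq\R^{d}$, set
\[
\Ra_{\tau}G(z):=\int_{\tau}G(\w,\ka_{\w}(z))\ud\w,\qquad\Ra:=\Ra_{\R^{d}},
\]
where functions on $\J$ are viewed as constant in $t$. For $G\in\G^{+}(\la,\delta)$ one has the trivial bound
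\begin{equation}\label{eq:trivial}
\|\Ra_{\tau}G\|_{p}\lesssim|\tau|\,[G]_{p,\tau},\qquad\text{where}\quad[G]_{p,\tau}:=\Big(\fint_{\tau}\|G(\w,\cdot)\|_{L^{p}(\R^{n+1})}^{p}\ud\w\Big)^{1/p}.
\end{equation}

Most of this article is devoted to the following statement.

\begin{theorem}\label{thm:model}
Let $p\in(2,\infty)$, and let $\veps_{0}$ be sufficiently small. Let $G_{k}\in\G(2^{k},2^{-k/2-1})$, for finitely many $k\geq0$, vanish for $\w\notin\Omega$.
\begin{enumerate}
\item\label{it:sub} If $p<\pc$ and $H=\Id$, then
\[
\Big\|\beta(t)\sum_{k}\Ra G_{k}\Big\|_{L^{p}(\R^{n+1})}\lesssim\Big\|\Big(\sum_{k}2^{-kd/2}|G_{k}|^{2}\Big)^{1/2}\Big\|_{L^{p}(\J)}.
\]
\item\label{it:super} If $p>\pc$, then
\[
\Big\|\beta(t)\sum_{k}\Ra G_{k}\Big\|_{L^{p}(\R^{n+1})}\lesssim\Big(\sum_{k}2^{-k(1+d/2)}\|G_{k}\|_{L^{p}(\J)}^{p}\Big)^{1/p}.
\]
\end{enumerate}
\end{theorem}

\subsection{Basic properties}

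We first describe the Lorentz rescaling. Let $|\w_{0}|\leq4$ and $0<\sigma\leq1$, and set $\dil_{\sigma}(y,v,t):=(\sigma^{2}y,\sigma v,t)$. For $|h|\leq10$, the phase
\[
\tilde{\phi}(z,h):=\sigma^{-2}\phi(\ka_{\w_{0}}^{-1}(\dil_{\sigma}z),\w_{0}+\sigma h)
\]
has the form \eqref{eq:phase}, with $\phi_{1}$ replaced by $\sigma^{-2}\psi_{1}(\w_{0},\dil_{\sigma}z,\sigma h)$. The derivatives of the latter function are bounded uniformly in $\w_{0}$ and $\sigma$. If $G\in\G^{+}(\la,\delta)$, then $\tilde{G}(h,z):=G(\w_{0}+\sigma h,\dil_{\sigma}z)$ satisfies the spectral condition of $\G^{+}(\la\sigma^{2},\delta/\sigma)$, and
\begin{equation}\label{eq:rescale}
(\Ra_{\w_{0}+\sigma\tau}G)\circ\ka_{\w_{0}}^{-1}\circ\dil_{\sigma}=\sigma^{d}\tilde{\Ra}_{\tau}\tilde{G}.
\end{equation}
Here $\tilde{\Ra}$ is the operator associated with $\tilde{\phi}$. Note that rescaling preserves $\la\delta^{2}$.

For a cube $\tau$ with side $r$ and center $\w_{\tau}$, define the plank
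\[
\Theta_{\tau}:=\Big\{\tfrac{\la}{C}\leq\rho\leq C\la,\ |\xi-\rho\w_{\tau}|\leq Cr\la,\ \Big|\theta-\tfrac{H\xi\cdot\xi}{2\rho}\Big|\leq Cr^{2}\la\Big\},
\]
where $C$ is large in terms of $n$, $A$ and $\mathcal{B}$.

\begin{lemma}\label{lem:localize}
Let $\la\geq1$, and let $G$ satisfy the spectral condition of $\G^{+}(\la,\delta)$. Let $\tau\subseteq[-4,4]^{d}$ be a cube of side $r\in[\delta,1]$, and suppose that $\veps_{0}\leq r^{2}$. Then there is a $\chi_{\tau}\in C^{\infty}_{c}(\R^{n+1})$, independent of $\la$, $\delta$, $\phi$ and $G$, such that the symbol of $\Pi_{\tau}:=\chi_{\tau}(D/\la)$ is supported in $\Theta_{\tau}$ and
\[
\|\partial^{\alpha}(1-\Pi_{\tau})\Ra_{\tau}G\|_{p}\lesssim_{r,\alpha,N}\la^{-N}[G]_{p,\tau}
\]
for all $1\leq p\leq\infty$, $N\geq0$ and all multi-indices $\alpha$.
\end{lemma}
\begin{proof}
Fix $\w\in\tau$. Write $G(\w,\cdot)=G(\w,\cdot)*\mathsf{k}$, where $\widehat{\mathsf{k}}(\la\,\cdot)$ is a smooth cutoff to the set where $1/(2A)\leq\rho\leq2A$, $|\xi|\leq2r\rho$ and $|\theta|\leq2r^{2}\rho$. For $\zeta=(\rho,\xi,\theta)$ in the spectrum of $\mathsf{k}$,
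\[
\partial_{z}(\zeta\cdot\ka_{\w}(z))=\big(\rho,\ \xi+\rho\w,\ \theta+H\w\cdot\xi+\tfrac{\rho}{2}H\w\cdot\w\big)+O(\veps_{0}\la).
\]
The linear map on the right preserves $\rho$ and $\theta-H\xi\cdot\xi/(2\rho)$. So we can take the symbol of $\Pi_{\tau}$ to equal $1$ on a $cr^{2}\la$-neighborhood of all these gradients.

Call a function negligible if all its derivatives are $O(\la^{-N}(1+|z-\ka_{\w}^{-1}(z')|)^{-N})$ for all $N$. Split $z\mapsto\mathsf{k}(\ka_{\w}(z)-z')$ using a smooth cutoff to the unit ball around $\ka_{\w}^{-1}(z')$. The outer part is negligible. The inner part is a superposition of localized exponentials $e^{i\zeta\cdot\ka_{\w}(z)}$, so integration by parts shows that $1-\Pi_{\tau}$ maps it to a negligible function. Now apply Schur's test and integrate over $\w$.
\end{proof}

\subsection{Decoupling}

We use the decoupling theorem in the following form. The second statement is \cite[Theorem 1.2]{BD15}. For the first, which follows from \cite{BD15,BD17}, see \cite[Theorem 2.1]{BHS}; it is stated there in the equivalent language of extension operators.

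\begin{theorem}[Bourgain--Demeter]\label{thm:BD}
Let $\veps>0$, let $B\geq2$ be dyadic, and let $v_{\tau}\in L^{\pc}(\R^{n+1})$ have spectrum in $\Theta_{\tau}$ for $\tau\in\Da_{1/B}$. Then
\[
\Big\|\sum_{\tau}v_{\tau}\Big\|_{\pc}\lesssim_{\veps}B^{\veps+d(\frac12-\frac1{\pc})}\Big(\sum_{\tau}\|v_{\tau}\|_{\pc}^{\pc}\Big)^{1/\pc}.
\]
If $H=\Id$, then the right-hand side may be replaced by $B^{\veps}(\sum_{\tau}\|v_{\tau}\|_{\pc}^{2})^{1/2}$.
\end{theorem}

The next proposition is a variant of the main result of \cite{BHS}. We need the loss to depend only on the ratio of the two angular scales, so we include the short proof.

\begin{proposition}\label{prop:decouple}
Let $\veps>0$, and let $\veps_{0}$ be small in terms of $\veps$. Let $\la^{-1/2}\leq\delta\leq\sigma\leq1$. Then, for $G\in\G^{+}(\la,\delta)$ and each cube $\tau\subseteq[-4,4]^{d}$ of side $\sigma$,
\begin{equation}\label{eq:decouple}
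\|\Ra_{\tau}G\|_{\pc}\lesssim_{\veps}(\sigma/\delta)^{\veps}(\sigma\delta)^{d/2}[G]_{\pc,\tau}.
\end{equation}
Moreover, for $G\in\G(\la,\delta)$ and each interval $I$ with $|I|\leq(\la\delta^{2})^{-1}$,
\begin{equation}\label{eq:bottom}
\|\Ra G\|_{L^{\pc}(\Rn\times I)}^{\pc}\lesssim_{\veps}\delta^{-\veps\pc}\la^{-1}\delta^{d}\|G\|_{L^{\pc}(\J)}^{\pc}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Df(\sigma)$ be the least constant with $\|\Ra_{\tau}G\|_{\pc}\leq\Df(\sigma)(\sigma\delta)^{d/2}[G]_{\pc,\tau}$ for all $\tau$ of side $\sigma$. Let $B$ be a large dyadic number, and let $\veps_{0}\leq B^{-2}$. By \eqref{eq:trivial}, $\Df(\sigma)\leq C_{B}$ if $\sigma\leq B\delta$. If $\sigma>B\delta$, rescale $\tau$ to $\Omega$ and apply Lemma \ref{lem:localize} and Theorem \ref{thm:BD} to the cubes in $\Da_{1/B}$. Since $\la\sigma^{2}\geq(\sigma/\delta)^{2}$, this gives
\[
\Df(\sigma)\leq C_{\veps}B^{\veps/2}\Df(\sigma/B)+C_{B}(\la\sigma^{2})^{-d}(\sigma/\delta)^{d/2}\leq C_{\veps}B^{\veps/2}\Df(\sigma/B)+C_{B}.
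\]
Choose $B$ with $2C_{\veps}\leq B^{\veps/2}$ and iterate to obtain \eqref{eq:decouple}. For \eqref{eq:bottom}, apply \eqref{eq:decouple} with $\sigma=1$ to $\beta(\la\delta^{2}(t-t'))G$, where $t'\in I$, and use \eqref{eq:numerology}.
\end{proof}

\section{The subcritical range}\label{sec:sub}

In this section we prove Theorem \ref{thm:model} \eqref{it:sub}. Throughout, $H=\Id$, $2<p<\pc$, $q:=p/2$ and $\vartheta:=p/\pc$. We abbreviate $[G]_{\tau}:=[G]_{p,\tau}$.

\subsection{Refined decoupling}

The first lemma shows that decoupling improves when a square function is small.

\begin{lemma}\label{lem:refined}
Let $\veps>0$ and let $B\geq2$ be dyadic. There are probability densities $W_{\tau}$, $\tau\in\Da_{1/B}$, with $\int|z|W_{\tau}(z)\ud z\lesssim_{\veps}B^{2}/\la$, such that
\[
\Big\|\sum_{\tau}v_{\tau}\Big\|_{p}\lesssim_{\veps}B^{\veps}\Big(B^{d(\frac12-\frac1p)}\Big(\sum_{\tau}\|v_{\tau}\|_{p}^{p}\Big)^{1/p}\Big)^{\vartheta}\Big\|\sum_{\tau}|v_{\tau}|^{2}*W_{\tau}\Big\|_{q}^{\frac{1-\vartheta}{2}}
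\]
whenever $v_{\tau}\in L^{p}(\R^{n+1})$ has spectrum in $\Theta_{\tau}$.
\end{lemma}
\begin{proof}
For a dyadic cube $\pi$ set $|z|_{\pi}:=\sup_{\zeta\in\Theta_{\pi}}|z\cdot\zeta|$. Then $|z|_{\tau}\leq|z|_{\pi}$ if $\tau\subseteq\pi$, and $|z|\lesssim B^{2}\la^{-1}|z|_{\tau}$ for $\tau\in\Da_{1/B}$. Let $K$ be a large dyadic number depending on $\veps$, and let $W_{\tau}$ be the normalized multiple of $(1+K^{-2}|z|_{\tau})^{-n-3}$. Discard those $\tau$ with $v_{\tau}=0$, and set
\[
M_{\tau}:=|v_{\tau}|^{2}*W_{\tau},\quad b:=\frac{\pc-p}{\pc/2-1}\in(0,2),\quad\mu_{\pi}:=\sum_{\tau\subseteq\pi}M_{\tau}^{b/2},\quad v_{\pi}:=\sum_{\tau\subseteq\pi}v_{\tau}.
\]
Since $|v_{\tau}|^{2}$ has spectrum in $\Theta_{\tau}-\Theta_{\tau}$, we have $|v_{\tau}|^{2}\lesssim_{K}M_{\tau}$. Moreover,
\begin{equation}\label{eq:moderate}
\mu_{\pi'}(z+z')\leq(1+K^{-2}|z'|_{\pi})^{n+3}\mu_{\pi'}(z)\qquad(\pi'\subseteq\pi).
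\end{equation}

Partition $\pi$ into dyadic cubes $\pi'$ of equal side, at least $1/B$, which are smaller than $\pi$ by a factor of at most $K$. We claim that
\begin{equation}\label{eq:weighted}
\int|v_{\pi}|^{\pc}\mu_{\pi}^{1-\pc/2}\leq C_{\veps}K^{\veps/2}\sum_{\pi'}\int|v_{\pi'}|^{\pc}\mu_{\pi'}^{1-\pc/2},
\end{equation}
with $C_{\veps}$ independent of $K$. After a linear symmetry of the cone, we may assume that $\pi=\Omega$ and $\la=1$, so that $|z|_{\pi}\eqsim|z|$. Fix a nonzero Schwartz function $\chi$ with small spectrum, and set $\chi_{z_{0}}(z):=\chi(K^{-2}(z-z_{0}))$. Theorem \ref{thm:BD} and H\"older's inequality yield
\begin{align*}
\|\chi_{z_{0}}v_{\pi}\|_{\pc}^{\pc}&\lesssim_{\veps}K^{\veps/2}\Big(\sum_{\pi'}\|\chi_{z_{0}}v_{\pi'}\|_{\pc}^{2}\Big)^{\pc/2}\\
&\leq K^{\veps/2}\mu_{\pi}(z_{0})^{\pc/2-1}\sum_{\pi'}\|\chi_{z_{0}}v_{\pi'}\|_{\pc}^{\pc}\,\mu_{\pi'}(z_{0})^{1-\pc/2}.
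\end{align*}
Divide by $\mu_{\pi}(z_{0})^{\pc/2-1}$, integrate over $z_{0}$ and use \eqref{eq:moderate} to obtain \eqref{eq:weighted}.

Now fix $K$ with $C_{\veps}\leq K^{\veps/2}$. Iterating \eqref{eq:weighted} gives
\[
\int|v_{\Omega}|^{\pc}\mu_{\Omega}^{1-\pc/2}\lesssim_{\veps}B^{\veps}\sum_{\tau}\int M_{\tau}^{p/2}\leq B^{\veps}\sum_{\tau}\|v_{\tau}\|_{p}^{p}.
\]
By H\"older's inequality, $\mu_{\Omega}\leq B^{d(1-b/2)}(\sum_{\tau}M_{\tau})^{b/2}$ and
\[
\int|v_{\Omega}|^{p}\leq\Big(\int|v_{\Omega}|^{\pc}\mu_{\Omega}^{1-\pc/2}\Big)^{\vartheta}\Big(\int\mu_{\Omega}^{p/b}\Big)^{1-\vartheta}.
\]
The lemma follows, because $(\frac1b-\frac12)(1-\vartheta)=(\frac12-\frac1p)\vartheta$.
\end{proof}

\subsection{An averaging lemma}

For $\tau,\tau'\in\Da_{r}$, write $\tau\sim\tau'$ if the closures of $\tau$ and $\tau'$ are disjoint but those of their parents are not. Let $C_{0}$ be a large constant.

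\begin{lemma}\label{lem:average}
There is a $c>0$ with the following property. Let $\delta=\la^{-1/2}$, $G\in\G^{+}(\la,\delta)$ and $u_{\tau}:=\Ra_{\tau}G$, and let $r\in[C_{0}\delta,1]$ be dyadic. Let
\[
\Sigma:=\sum(u_{\tau}\overline{u_{\tau'}})*W_{\tau\tau'},
\]
where the sum is over any set of pairs $\tau\sim\tau'$ in $\Da_{r}$, and the $W_{\tau\tau'}$ are probability measures with $\int|z|\ud W_{\tau\tau'}\leq r$. Then, for all $N$,
\begin{equation}\label{eq:Sigmafreq}
\Big\|\Sigma-\sum_{\la r/C\leq2^{j}\leq C\la}P_{j}\Sigma\Big\|_{q}\lesssim_{N}\la^{-N}[G]_{\Omega}^{2}.
\end{equation}
If $\Df\geq1$ and $\|u_{\tau}\|_{p}\leq\Df(\delta r)^{d/2}[G]_{\tau}$ for all $\tau\in\Da_{r}$, then
\begin{equation}\label{eq:Sigmagain}
\|\Sigma\|_{q}\lesssim r^{c}\Df^{2}\delta^{d}[G]_{\Omega}^{2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\w\in\tau$ and $\w'\in\tau'$, so that $|\w-\w'|\eqsim r$. We argue as for Lemma \ref{lem:localize}, now with $\widehat{\mathsf{k}}$ a smooth cutoff to $\rho\eqsim\la$ and $|\xi|,|\theta|\lesssim\la^{1/2}$. For $\zeta,\zeta'$ in this set, the phase $\zeta\cdot\ka_{\w}(z)-\zeta'\cdot\ka_{\w'}(z)$ differs from $\rho\phi(z,\w)-\rho'\phi(z,\w')$ by a function whose derivatives of positive order are $O(\la^{1/2})$. For large $C_{0}$, its gradient is therefore comparable to $|\rho-\rho'|+\la r\geq\la^{1/2}$, and its higher derivatives are bounded by a multiple of this quantity. So the multiplier in \eqref{eq:Sigmafreq} maps $\mathsf{k}(\ka_{\w}(z)-z')\overline{\mathsf{k}(\ka_{\w'}(z)-z'')}$ to a function of size
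\[
O\big(\la^{-N}(1+|\ka_{\w}(z)-z'|)^{-N}(1+|\ka_{\w'}(z)-z''|)^{-N}\big).
\]
Young's and H\"older's inequalities now give \eqref{eq:Sigmafreq}.

There are $O(\log(2/r))$ values of $j$ in \eqref{eq:Sigmafreq}, so it suffices to prove \eqref{eq:Sigmagain} for each $P_{j}\Sigma$. Note that $2^{j}r\gtrsim\la r^{2}\geq1$. We may assume that each $\tau$ is paired with at most one $\tau'$. Set
\[
F_{\tau}:=P_{j}\big((u_{\tau}\overline{u_{\tau'}})*W_{\tau\tau'}\big),\qquad a_{\tau}:=\Df^{2}(\delta r)^{d}[G]_{\tau}[G]_{\tau'}.
\]
Then $\|F_{\tau}\|_{q}\lesssim a_{\tau}$, and
\begin{equation}\label{eq:atau}
\sum_{\tau}a_{\tau}\leq r^{-d/q'}\Big(\sum_{\tau}a_{\tau}^{q}\Big)^{1/q}\lesssim\Df^{2}\delta^{d}[G]_{\Omega}^{2}.
\end{equation}

Let $V_{\w}$ be the vector field which equals $\partial_{t}$ in the coordinates $\ka_{\w}$, and put $V_{\tau}:=V_{\w_{\tau}}$. Apply \eqref{eq:rescale} with $\w_{0}=\w_{\tau}$ and $\sigma=r$, and then apply Lemma \ref{lem:localize} to the resulting unit cubes. This gives
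\[
\|V_{\tau}u_{\tau'}\|_{p}\lesssim\la r^{2}\|u_{\tau'}\|_{p}+(\la r^{2})^{-d}r^{d}[G]_{\tau'}\lesssim\la r^{2}\Df(\delta r)^{d/2}[G]_{\tau'},
\]
and the same with $\tau'$ replaced by $\tau$. The commutator of $V_{\tau}$ and convolution with $\mathsf{k}':=P_{j}W_{\tau\tau'}$ has $L^{q}$ norm $\lesssim\|\mathsf{k}'\|_{1}+\||z|\nabla\mathsf{k}'\|_{1}\lesssim2^{j}r$. Hence $\|V_{\tau}F_{\tau}\|_{q}\lesssim2^{j}ra_{\tau}$.

Next we freeze the vector fields. Let $\chi$ be a Schwartz function with small spectrum and $\|\chi\|_{q}=1$, and set
\[
F_{\tau,z_{0}}(z):=r^{-\frac{n+1}{2q}}\chi(r^{-1/2}(z-z_{0}))F_{\tau}(z).
\]
This function has spectrum in $|\zeta|\eqsim2^{j}$. Let $\|\cdot\|_{*}$ be the $L^{q}$ norm in $(z,z_{0})$. Then $\|P_{j}\Sigma\|_{q}=\|\sum_{\tau}F_{\tau,z_{0}}\|_{*}$, and
\begin{equation}\label{eq:transport}
\|V_{\tau}(z_{0})\cdot\nabla F_{\tau,z_{0}}\|_{*}\lesssim(2^{j}r+2^{j}r^{1/2}+r^{-1/2})a_{\tau}\lesssim2^{j}r^{1/2}a_{\tau}.
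\end{equation}
Let $Q_{\tau}:=\varsigma(2^{-j}r^{-1/4}V_{\tau}(z_{0})\cdot D)$, where $\varsigma\in C^{\infty}_{c}(\R)$ equals $1$ near zero. By \eqref{eq:transport}, $\|(1-Q_{\tau})F_{\tau,z_{0}}\|_{*}\lesssim r^{1/4}a_{\tau}$. These terms are acceptable, by \eqref{eq:atau}.

It remains to treat $\sum_{\tau}Q_{\tau}F_{\tau,z_{0}}$. One has $V_{\w}(z_{0})=(\frac12\w\cdot\w,-\w,1)+O(\veps_{0})$, in the $C^{2}$ norm in $\w$. So for each unit vector $\zeta$, the function $\w\mapsto V_{\w}(z_{0})\cdot\zeta$, or one of its pure derivatives of order at most two, is bounded away from zero on $\Omega$. By the sublevel set estimate, $|V_{\tau}(z_{0})\cdot\zeta|\lesssim r^{1/4}$ for only $O(r^{1/8-d})$ cubes $\tau$. Let $\tilde{P}_{j}$ be a wider version of $P_{j}$. By Plancherel's theorem, the map $(f_{\tau})_{\tau}\mapsto\sum_{\tau}Q_{\tau}\tilde{P}_{j}f_{\tau}$ has norm $O(r^{1/16-d/2})$ from $\ell^{2}(L^{2})$ to $L^{2}$. Its norm is $O(1)$ from $\ell^{1}(L^{1})$ to $L^{1}$, and $O(r^{-d})$ from $\ell^{\infty}(L^{\infty})$ to $L^{\infty}$. Since $1<q<\infty$, it has norm $O(r^{c-d/q'})$ from $\ell^{q}(L^{q})$ to $L^{q}$. Another application of \eqref{eq:atau} finishes the proof.
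\end{proof}

\subsection{The estimate at a single frequency}

Let $r_{0}$ be the least dyadic number with $r_{0}\geq C_{0}\delta$. For a dyadic cube $\pi$ of side at least $r_{0}$, the Whitney decomposition of $\pi\times\pi$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Whitney}
|u_{\pi}(z)|^{2}=\sum_{r\geq r_{0}}\ \sum_{\substack{\tau,\tau'\in\Da_{r},\ \tau\sim\tau'\\ \tau,\tau'\subseteq\pi}}u_{\tau}(z)\overline{u_{\tau'}(z)}+O\Big(\delta^{d}\int_{\pi}|G(\w,\ka_{\w}(z))|^{2}\ud\w\Big).
\end{equation}
For smaller $\pi$ the same holds, with an empty sum.

\begin{proposition}\label{prop:subsingle}
Let $\veps_{0}$ be sufficiently small, $\delta=\la^{-1/2}$ and $G\in\G^{+}(\la,\delta)$. Then $\|\Ra_{\tau}G\|_{p}\lesssim\delta^{d/2}|\tau|^{1/2}[G]_{\tau}$ for all dyadic $\tau\subseteq\Omega$.
\end{proposition}
\begin{proof}
Let $\Df\geq1$ be the least constant for which this holds for the given $G$ and all $\tau$. It is finite by \eqref{eq:trivial}. Let $\veps:=c(1-\vartheta)/4$, with $c$ as in Lemma \ref{lem:average}. Let $B$ be a large dyadic number, and let $\veps_{0}\leq B^{-2}$.

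Fix $\tau$ and rescale it to $\Omega$. This multiplies $\Df$ by at most a constant. Normalize so that $\delta^{d/2}[G]_{\Omega}=1$. If the rescaled $\la$ is bounded in terms of $B$, then $\|u_{\Omega}\|_{p}\leq C_{B}$ by \eqref{eq:trivial}. So we may assume that $r_{0}\leq1/B$, and that the densities in Lemma \ref{lem:refined} have first moments at most $\delta$. Then \eqref{eq:Whitney} and Lemma \ref{lem:average} yield
\[
\Big\|\sum_{\pi\in\Da_{1/B}}|u_{\pi}|^{2}*W_{\pi}\Big\|_{q}\lesssim1+\sum_{r\leq1/B}r^{c}\Df^{2}\lesssim1+B^{-c}\Df^{2}.
\]
Apply Lemma \ref{lem:refined} to $v_{\pi}:=\Pi_{\pi}u_{\pi}$. By Lemma \ref{lem:localize}, $\|u_{\pi}-v_{\pi}\|_{p}\leq C_{B}$. Taking the supremum over $\tau$, we arrive at
\[
\Df\leq CB^{\veps}(\Df+C_{B})^{\vartheta}(B^{-c}\Df^{2}+C_{B})^{\frac{1-\vartheta}{2}}+C_{B},
\]
with $C$ independent of $B$. As $\Df\to\infty$, the right-hand side is asymptotic to $CB^{-\veps}\Df$. Choosing $B$ with $CB^{-\veps}\leq1/2$, we obtain $\Df\lesssim1$.
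\end{proof}

\subsection{Summing over frequencies}

\begin{proof}[Proof of Theorem \ref{thm:model} \eqref{it:sub}]
Replace $G_{k}$ by $\beta(t)G_{k}\in\G^{+}(2^{k},2^{-k/2})$. Set $u_{k,\tau}:=\Ra_{\tau}G_{k}$ and $\mathbf{G}:=(\sum_{k}2^{-kd/2}|G_{k}|^{2})^{1/2}$. Let $\Df$ be the least constant such that
\[
\Big\|\Big(\sum_{k}|u_{k,\tau}|^{2}\Big)^{1/2}\Big\|_{p}\leq\Df|\tau|^{1/2}[\mathbf{G}]_{\tau}
\]
for all dyadic $\tau$. It is finite by \eqref{eq:trivial}. By Lemma \ref{lem:localize} with $\tau=\Omega$ and Littlewood--Paley theory, it suffices to show that $\Df\lesssim1$.

Fix $\tau$ and rescale it to $\Omega$, relabelling so that $G_{k}$ again has frequency $2^{k}$. Let $\Sigma_{k,r}$ be the sum of $u_{k,\tau}\overline{u_{k,\tau'}}$ over all $\tau\sim\tau'$ in $\Da_{r}$ if $r\geq C_{0}2^{-k/2}$, and let $\Sigma_{k,r}:=0$ otherwise. By \eqref{eq:Whitney},
\[
\Big\|\sum_{k}|u_{k,\Omega}|^{2}\Big\|_{q}\lesssim[\mathbf{G}]_{\Omega}^{2}+\sum_{r}\Big\|\sum_{k}\Sigma_{k,r}\Big\|_{q}.
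\]
The definition of $\Df$ gives $\|\sum_{k}|\Sigma_{k,r}|\|_{q}\lesssim\Df^{2}[\mathbf{G}]_{\Omega}^{2}$. Proposition \ref{prop:subsingle} and \eqref{eq:Sigmagain} give
\[
\big\|\sup_{k}|\Sigma_{k,r}|\big\|_{q}\lesssim r^{c}\Big(\sum_{k}2^{-kdp/4}[G_{k}]_{\Omega}^{p}\Big)^{2/p}\leq r^{c}[\mathbf{G}]_{\Omega}^{2}.
\]
Hence $\|(\sum_{k}|\Sigma_{k,r}|^{2})^{1/2}\|_{q}\lesssim r^{c/2}\Df[\mathbf{G}]_{\Omega}^{2}$. Now use \eqref{eq:Sigmafreq}, and apply Littlewood--Paley theory for each of the $O(\log(2/r))$ values of $k-j$. The errors in \eqref{eq:Sigmafreq} occur only for $2^{k}\geq r^{-2}$, so
\[
\Big\|\sum_{k}\Sigma_{k,r}\Big\|_{q}\lesssim\big(\log(2/r)r^{c/2}\Df+r\big)[\mathbf{G}]_{\Omega}^{2}.
\]
Summing over $r$ yields $\Df^{2}\lesssim1+\Df$.
\end{proof}

\section{A splitting lemma}\label{sec:split}

In this section we show that a sparse set of jets cannot carry graphs of two different curvatures. More precisely, one can attach a single curvature to each jet so that every graph meets the wrongly labelled part of the set in small measure. For $f\in C^{1}([0,1]^{d})$, write $jf(h):=(h,f(h),\partial f(h))\in\J$.

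\begin{lemma}\label{lem:split}
There exist $\alpha\in(0,10^{-3})$ and $L_{0}$, depending only on $n$, such that the following holds for $L\geq L_{0}$. Let $H'$ be a symmetric matrix such that $H'$ and its inverse have norm at most $2$. Let $g:\J\to[0,1]$ be a Borel function such that, for all $h$ and $w$,
\begin{enumerate}
\item\label{it:g1} $\int_{Q}g(h,w')\ud w'\leq L^{-1/5}$ for every unit cube $Q\subseteq\Rn$;
\item\label{it:g2} $|g(h,w+(y,v))-g(h,w)|\leq L^{2}|y|+L|v|$ for all $(y,v)$.
\end{enumerate}
Then there is a Borel function $\mathfrak{a}:\J\to[-1,1]$ such that
\begin{equation}\label{eq:split}
\int_{[0,1]^{d}}g(jf(h))\,\ind\big\{|\mathfrak{a}(jf(h)+(0,y,v))-a|>L^{-\alpha}\big\}\ud h\leq L^{-\alpha}
\end{equation}
whenever $|a|\leq1$, $|y|\leq L^{\alpha-2}$, $|v|\leq L^{\alpha-1}$, and $f\in C^{2}([0,1]^{d})$ satisfies $|\partial^{2}f-aH'|\leq L^{-1/2}$.
\end{lemma}
\begin{proof}
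Set $m:=1000n$, $\alpha:=1/(1000nm)$, $\Lambda:=\lfloor L^{1/(m+2)}\rfloor$ and $r_{k}:=\Lambda^{-k}$. Then $r_{m+2}\eqsim1/L$ and $L^{\alpha}\leq\Lambda$. Constants in this proof depend only on $n$.

\emph{Step 1: the group.} We view $\J$ as the Heisenberg group, with
\[
(h,y,v)(h',y',v'):=(h+h',y+y'+v\cdot h',v+v')
\]
and quasi-norm $\|(h,y,v)\|:=|h|+|y|^{1/2}+|v|$. Balls of radius $r$ have measure $\eqsim r^{2n}$, and right multiplication by $(0,y,v)$ is addition of $(0,y,v)$. For $0\leq k\leq m$ set
\[
g_{k}(e):=L^{-1}+r_{k}^{-2n}\int_{\J}g(ee')(1+\|e'\|/r_{k})^{-2n-1}\ud e'.
\]
By \eqref{it:g1}, $g_{0}\lesssim L^{-1/5}$. Moreover, for each constant $C$,
\begin{equation}\label{eq:gk}
g_{k}(ee')\eqsim g_{k}(e)\ \text{ if }\|e'\|\leq Cr_{k},\qquad\fint_{\|e'\|\leq Cr_{k}}g_{k+1}(ee')\ud e'\lesssim g_{k}(e).
\end{equation}
For $|a|\leq1$, the map $\mathsf{p}_{a}(h):=(h,\frac a2H'h\cdot h,aH'h)$ is a homomorphism from $\R^{d}$ to $\J$. Set
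\[
A_{k,a}F(e):=\fint_{|h|\leq r_{k}}F(e\,\mathsf{p}_{a}(h))\ud h.
\]

\emph{Step 2: four averages.} Let $\mathcal{N}:=\Lambda^{-4}\Z\cap[-1,1]$ and $\nu:=L^{-\alpha}/2$. Fix $a,b\in\mathcal{N}$ with $|a-b|\geq\nu$, and let $(c_{1},c_{2},c_{3},c_{4}):=(b,a,b,a)$. For $0\leq k<m$ and $1\leq l\leq4$, define
\[
g_{k,0}:=g_{k+1},\qquad g_{k,l}:=A_{k,c_{l}}g_{k,l-1},\qquad R_{k,l}:=g_{k,l-1}/g_{k,l}.
\]
We need three properties of these functions. Firstly,
\begin{equation}\label{eq:Rconst}
R_{k,l}(ee')\eqsim R_{k,l}(e)\quad\text{if }\|e'\|\lesssim r_{k+2}.
\end{equation}
Indeed, $g_{k,l}(e)$ is an average of values $g_{k+1}(ee'')$ with $\|e''\|\lesssim r_{k}$, and for such $e''$ one has $\|(e'')^{-1}e'e''\|\lesssim\|e'\|+(r_{k}\|e'\|)^{1/2}\lesssim r_{k+1}$. Secondly,
\begin{equation}\label{eq:Rmean}
\fint_{|h|\leq r_{k}/2}R_{k,l}(e\,\mathsf{p}_{c_{l}}(h))\ud h\leq2^{d},
\end{equation}
because on this set the denominator of $R_{k,l}$ is at least $2^{-d}$ times the mean of the numerator. Thirdly,
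\begin{equation}\label{eq:mix}
g_{k,4}\lesssim\nu^{-n}(\log\Lambda)g_{k}.
\end{equation}
To see this, note that $g_{k,4}(e)$ is the mean over $|h_{1}|,\ldots,|h_{4}|\leq r_{k}$ of $g_{k+1}(ee')$, where
\[
e'=\mathsf{p}_{a}(h_{1})\mathsf{p}_{b}(h_{2})\mathsf{p}_{a}(h_{3})\mathsf{p}_{b}(h_{4})=\mathsf{p}_{a}(h')\mathsf{p}_{b}(h'')(0,y,0)
\]
with $h':=h_{1}+h_{3}$, $h'':=h_{2}+h_{4}$ and $y:=(b-a)H'h_{2}\cdot h_{3}$. At the cost of a constant, we may let $h'$ and $h''$ range over $[-2r_{k},2r_{k}]^{d}$ independently of $h_{2}$ and $h_{3}$. The proportion of $(h_{2},h_{3})$ for which $y$ lies in a given interval of length $r_{k+1}^{2}$ is
\[
\lesssim\fint_{|h_{2}|\leq r_{k}}\min\Big(1,\frac{r_{k+1}^{2}}{\nu r_{k}|h_{2}|}\Big)\ud h_{2}\lesssim\nu^{-1}\Lambda^{-2}\log\Lambda.
\]
On such an interval $g_{k+1}(ee')$ is comparable to a constant. So, at the cost of $\nu^{-1}\log\Lambda$, we may let $y$ be uniformly distributed over $|y|\lesssim r_{k}^{2}$. The map $(h',h'',y)\mapsto e'$ is injective, with Jacobian $|a-b|^{d}|\det H'|\gtrsim\nu^{d}$. Now \eqref{eq:mix} follows from \eqref{eq:gk}.

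\emph{Step 3: the labels.} Call $e\in\J$ heavy if $g_{m}(e)\geq L^{-1/10}$. At a heavy point, \eqref{eq:mix} gives
\[
\prod_{k=0}^{m-1}\prod_{l=1}^{4}R_{k,l}=\prod_{k=0}^{m-1}\frac{g_{k+1}}{g_{k,4}}\gtrsim\Big(\frac{\nu^{n}}{\log\Lambda}\Big)^{m}\frac{g_{m}}{g_{0}}\geq L^{9/100}.
\]
Group the factors on the left into eight products, according to $l$ and the parity of $k$, and say that such a product has type $c_{l}$. At a heavy point, one of the eight is at least $L^{1/100}$. For $c\in\mathcal{N}$, let $F_{c}$ be the sum of all products of type $c$, over all admissible pairs $(a,b)$. This sum has $O(\Lambda^{4})$ terms. Define $\mathfrak{a}(e)$ to be the least $c\in\mathcal{N}$ which minimizes $F_{c}(e)$. If $e$ is heavy and $|\mathfrak{a}(e)-c|\geq\nu$, then
\begin{equation}\label{eq:wrong}
F_{c}(e)=\max(F_{c}(e),F_{\mathfrak{a}(e)}(e))\geq L^{1/100}.
\end{equation}

\emph{Step 4: heavy points.} Let $a$, $y$, $v$ and $f$ be as in the statement, and let $c\in\mathcal{N}$ be closest to $a$. Set $\Gamma(h):=jf(h)+(0,y,v)$. One has $\|(0,y,v)\|\lesssim r_{m+1}$ and $|\partial^{2}f-cH'|\lesssim\Lambda^{-4}$. So Taylor's formula yields
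\[
\Gamma(h_{0}+h)=jf(h_{0})\,\mathsf{p}_{c}(h)\,e',\qquad\|e'\|\lesssim\Lambda^{-2}|h|+r_{m+1}.
\]
Suppose that $c_{l}=c$ and $k<m$. By \eqref{eq:Rconst} and \eqref{eq:Rmean}, $R_{k,l}\circ\Gamma$ has bounded mean on each cube of side $r_{k}$, and it is comparable to a constant on each cube of side $r_{k+2}$. In a product of type $c$ we can therefore integrate out the factors one at a time, starting with the largest $k$. This shows that $\int_{[0,1]^{d}}F_{c}\circ\Gamma\lesssim\Lambda^{4}$. By \eqref{eq:wrong}, the $h$ for which $\Gamma(h)$ is heavy contribute $O(\Lambda^{4}L^{-1/100})$ to \eqref{eq:split}.

\emph{Step 5: the remaining points.} Partition $[0,1]^{d}$ into cubes $\tau$ of side $r_{m}$, and suppose that $\Gamma(h_{0})$ is not heavy for some $h_{0}\in\tau$. For $h\in\tau$ put $\eta:=g(jf(h))$. By \eqref{it:g2}, $g\geq\eta/2$ at all points $jf(h)+(0,y',v')$ with $|y'|\leq\eta/(4L^{2})$ and $|v'|\leq\eta/(4L)$. These points lie within distance $O(r_{m})$ of $\Gamma(h_{0})$. Hence
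\[
L^{-n-1}\int_{\tau}g(jf(h))^{n+1}\ud h\lesssim r_{m}^{2n}L^{-1/10}.
\]
Since $Lr_{m}\eqsim\Lambda^{2}$, we get $\fint_{\tau}g\circ jf\lesssim\Lambda^{2}L^{-1/(10n+10)}$.

Altogether, the integral in \eqref{eq:split} is $O(\Lambda^{4}L^{-1/100}+\Lambda^{2}L^{-1/(10n+10)})$. This is at most $L^{-\alpha}$ for large $L$, since $\Lambda\leq L^{1/(1000n)}$.
\end{proof}

\section{The supercritical range}\label{sec:super}

In this section we prove Theorem \ref{thm:model} \eqref{it:super}. The signature of $H$ is arbitrary.

\subsection{Angular averages}

For $0<\sigma\leq1\leq L$ and $G$ on $\J$, set
\begin{gather*}
\Box(\sigma,L):=\{(y,v)\mid|y|\leq L/\la,\ |v|\leq L/(\la\sigma)\},\\
\|G\|_{\sigma,L}:=\sup_{\w,w_{1}}\Big(\fint_{w_{1}+\Box(\sigma,L)}|G(\w,w)|^{2}\ud w\Big)^{1/2}.
\end{gather*}
The mean of $|G(\w,\cdot)|^{2}$ over any larger axis-parallel box is $O(\|G\|_{\sigma,L}^{2})$. Given a radius $r$, define
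\begin{align*}
\A^{t}_{w_{0}}F(\w,w)&:=\fint_{|h|\leq r}F(\w+h,S_{h}w+\Psi(\w,w_{0},t,h))\ud h,\\
\A^{t}F(\w,w)&:=\A^{t}_{w}F(\w,w).
\end{align*}
By \eqref{eq:transition} and Fubini's theorem, for $z=(x,t)$,
\begin{equation}\label{eq:exact}
\A^{t}F(\w,w_{\w}(z))=(2r)^{-d}\Ra_{\w+[-r,r]^{d}}F(z),\qquad\Ra(\A^{t}F)(z)=\Ra F(z).
\end{equation}
The frozen averages $\A^{t}_{w_{0}}$ have the advantage that they act exactly on spectra.

\begin{lemma}\label{lem:frozen}
Let $F\in\G(\la,\delta)$ and $\delta\leq r\leq1$. Denote the integrand in $\A^{t}_{w_{0}}F(\w,w)$ by $F_{h}(w)$.
\begin{enumerate}
\item\label{it:fr1} One has $|\A^{t}_{w_{0}}F-\A^{t'}_{w_{0}'}F|\lesssim\la r^{2}(|w_{0}-w_{0}'|+|t-t'|)\|F\|_{\infty}$.
\item\label{it:fr2} Let $\chi$ be a Schwartz function on $\Rn$ with spectrum in $\{|\rho|\leq\la\eta/r,\ |\xi|\leq\la\eta\}$, where $\eta\leq r/(2A)$. Then $\chi F_{h}$ has spectrum in $\{|\xi-\rho h|\leq(\delta+C\eta)\rho\}$, and
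\[
\|\chi\A^{t}_{w_{0}}F(\w,\cdot)\|_{2}^{2}\leq\Big(\frac{\delta+C\eta}{r}\Big)^{d}\fint_{|h|\leq r}\|\chi F_{h}\|_{2}^{2}\ud h.
\]
\item\label{it:fr3} If $\sigma\eqsim r$ and $L\geq1$, then
\begin{align*}
\|\A^{t}_{w_{0}}F\|_{\sigma,L}&\lesssim(\delta/r+1/L)^{1/2}\|F\|_{\sigma,L},\\
\|\A^{t}F\|_{\sigma,L}&\lesssim\big((\delta/r+1/L)^{1/2}+Lr\big)\|F\|_{\infty}.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{it:fr1}: Combine \eqref{eq:transition} with the Bernstein inequalities $|\partial_{y}F|\lesssim\la\|F\|_{\infty}$ and $|\partial_{v}F|\lesssim\la\delta\|F\|_{\infty}$.

\eqref{it:fr2}: The function $F_{h}$ has spectrum in $\{\rho\geq\la/A,\ |\xi-\rho h|\leq\delta\rho\}$, which gives the first statement. A fixed frequency $(\rho,\xi)$ thus occurs only for $h$ in a cube of side $2(\delta+C\eta)$. Apply Plancherel's theorem and the Cauchy--Schwarz inequality in $h$.

\eqref{it:fr3}: Use \eqref{it:fr2} with $\eta=r/(2AL)$, and with $\chi$ adapted to $w_{1}+\Box(\sigma,L)$ and at least $1$ there. Since $S_{h}\Box(\sigma,L)\subseteq C\Box(\sigma,L)$, we have $\|\chi F_{h}\|_{2}^{2}\lesssim|\Box(\sigma,L)|\,\|F\|_{\sigma,L}^{2}$. This proves the first inequality. For the second, take $w_{0}=w_{1}$ and use \eqref{it:fr1}.
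\end{proof}

\subsection{Passing from one scale to the next}

Let $\gamma:=\alpha/10$, with $\alpha$ as in Lemma \ref{lem:split}. For $\la^{-1/2}\leq\delta\leq1$ set
\[
X(\delta):=\min(\la^{1/2}\delta,1/\delta).
\]
This measures the distance from $\delta$ to the two extreme angular scales. Let $B(\delta)$ be the largest power of two with $B(\delta)\leq X(\delta)^{\gamma}$. We say that $G\in\G(\la,\delta)$ is \emph{$\delta$-sparse} if $|G|\leq1$ and
\[
\|G\|_{\delta,L}\leq B(\delta)L^{-1/4}\qquad(1\leq L\leq X(\delta)^{1/2}).
\]
In this subsection we write $X:=X(\delta)$, $B:=B(\delta)$ and $\delta':=B\delta$, and we assume that $X$ is sufficiently large. Then
\begin{equation}\label{eq:slow}
X/B\leq X(\delta')\leq BX,\qquad B(\delta')\geq B^{9/10}.
\end{equation}

The next proposition will be applied an unbounded number of times. It is therefore essential that the constant in \eqref{eq:Bessel} is close to $1$.

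\begin{proposition}\label{prop:step}
Let $G$ be $\delta$-sparse and vanish for $|\w|>2$. Let $I$ be an interval of length $\ell$, with $B^{-2}\leq\la\delta^{2}\ell\leq1$, which is partitioned into intervals $I'$ of length $\ell':=(\la\delta'^{2}B)^{-1}$. Then there are linear contractions $\M_{I'}$ on $L^{\infty}(\J)$, depending on $G$, with the following properties.
\begin{enumerate}
\item\label{it:step1} $\M_{I'}$ maps $\G(\la,\delta)$ to $\G(\la,\delta')$, except that it enlarges the range of $\rho$ by at most $2\la/B$ and the support in $\w$ by at most $\delta'$. For all $F\in\G(\la,\delta)$,
\begin{equation}\label{eq:Bessel}
\delta'^{d}\sum_{I'}\|\M_{I'}F\|_{2}^{2}\leq(1+C/B)\,\delta^{d}\|F\|_{2}^{2}.
\end{equation}
\item\label{it:step2} $\M_{I'}G$ is $\delta'$-sparse.
\item\label{it:step3} $|\Ra G(x,t)-\Ra\M_{I'}G(x,t)|\lesssim1/B$ if $t\in I'$ and $\operatorname{dist}(t,\partial I')\geq\ell'/B$.
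\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: assigning a time to each jet.} We construct disjoint Borel sets $E_{I'}\subseteq\J$ such that
\begin{equation}\label{eq:assign}
\int|G(\w,w_{\w}(z))|\,\ind\{(\w,w_{\w}(z)+w')\notin E_{I'}\}\ud\w\lesssim1/B
\end{equation}
for all $z=(x,t)$ as in \eqref{it:step3} and all $w'\in\Box(\delta,B^{2})$.

Set $L:=X^{1/2}$ and $\sigma:=L\delta$. Then $\sigma\leq1/L$, $\ell\leq1/L$ and $B^{5}\leq L^{\alpha}$. Let
\[
\mathbf{B}:=\{(y,v)\mid|y|\leq\ell\sigma^{2},\ |v|\leq\ell\sigma\}.
\]
By \eqref{eq:transition}, for $z,z'\in\Rn\times I$ and $|\w-\w'|\leq\sigma$,
\begin{equation}\label{eq:stay}
w_{\w}(z)-w_{\w}(z')\in C\mathbf{B}\quad\Longrightarrow\quad w_{\w'}(z)-w_{\w'}(z')\in C'\mathbf{B}.
\end{equation}
Cover $[-3,3]^{d}$ by disjoint cubes $\w_{0}+\sigma[0,1)^{d}$, and fix one of them. Let $t_{I}$ be the center of $I$. Call $z_{0}\in\Rn\times\{t_{I}\}$ a reference point if $w_{\w_{0}}(z_{0})\in\ell\sigma^{2}\Z\times\ell\sigma\Z^{d}$. Each $w$ equals $w_{\w}(z')$ for some $z'\in\Rn\times\{t_{I}\}$. By \eqref{eq:stay}, we can thus assign to each $(\w,w)$ over the cube, in a Borel manner, a reference point $z_{0}$ with $w-w_{\w}(z_{0})\in C\mathbf{B}$. For each reference point, consider the chart
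\[
\Xi(h,y,v):=\big(\w_{0}+\sigma h,\ w_{\w_{0}+\sigma h}(z_{0})+(\ell\sigma^{2}y,\ell\sigma v)\big).
\]
Let $g:=c|G|\circ\Xi$ for $h\in[0,1]^{d}$, and $g:=0$ otherwise. Note that
\begin{equation}\label{eq:chartsize}
B^{-2}L^{2}\leq\la\ell\sigma^{2}\leq L^{2},\qquad B^{-2}L\leq\la\delta\ell\sigma\leq L.
\end{equation}
By the upper bounds and Bernstein's inequality, $g$ satisfies condition \eqref{it:g2} of Lemma \ref{lem:split} if $c$ is small. By the lower bounds, the integrals in condition \eqref{it:g1} are $\lesssim\|G\|_{\delta,L/B^{2}}\leq B^{3/2}L^{-1/4}$, so that condition holds as well. Apply the lemma with
\[
H':=\partial_{t}\partial_{h}^{2}\psi(\w_{0},w_{\w_{0}}(z_{0}),t_{I},0)=H+O(\veps_{0}).
\]
At the jets to which $z_{0}$ is assigned, set $\mathfrak{t}:=t_{I}+\ell\,\mathfrak{a}\circ\Xi^{-1}$. Finally, let $E_{I'}:=\{\mathfrak{t}\in I'\}$.

Now fix $z$ and $w'$ as in \eqref{eq:assign}. By \eqref{eq:chartsize}, in each chart $w'$ is a shift $(y,v)$ with $|y|\leq B^{4}L^{-2}$ and $|v|\leq B^{4}L^{-1}$, as allowed in Lemma \ref{lem:split}. Suppose that $z_{0}$ is assigned to $(\w,w_{\w}(z)+w')$ for some $\w$ in the cube. Then $w_{\w_{0}}(z)-w_{\w_{0}}(z_{0})\in C\mathbf{B}$, by \eqref{eq:stay}, so there are only $O(1)$ such $z_{0}$. For each of them, set
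\[
f(h):=(\ell\sigma^{2})^{-1}\big(\phi(z,\w_{0}+\sigma h)-\phi(z_{0},\w_{0}+\sigma h)\big).
\]
Then $\Xi(jf(h))=(\w,w_{\w}(z))$ for $\w=\w_{0}+\sigma h$, and
\begin{align*}
\partial^{2}f(h)&=\ell^{-1}\big((\partial_{h}^{2}\psi)(\w_{0},w_{\w_{0}}(z),t,\sigma h)-(\partial_{h}^{2}\psi)(\w_{0},w_{\w_{0}}(z_{0}),t_{I},\sigma h)\big)\\
&=aH'+O(\sigma+\ell)=aH'+O(1/L),
\end{align*}
where $a:=(t-t_{I})/\ell$. If $\mathfrak{t}\notin I'$, then $|\mathfrak{t}-t|\geq\ell'/B\geq B^{-4}\ell>L^{-\alpha}\ell$. So \eqref{eq:split} shows that the cube contributes $O(\sigma^{d}L^{-\alpha})$ to \eqref{eq:assign}. Summing over the cubes proves \eqref{eq:assign}.

\emph{Step 2: the operators.} Let $\mathsf{k}\geq0$ be a Schwartz function of integral one, adapted to $\Box(\delta,B)$, with spectrum in $\{|\rho|\leq\la/B,\ |\xi|\leq\la\delta/B\}$. Set
\[
b_{I'}(\w,w):=\int\ind_{E_{I'}}(\w,w+w')\mathsf{k}(w')\ud w'.
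\]
Then $b_{I'}\geq0$ and $\sum_{I'}b_{I'}\leq1$. Multiplication by $b_{I'}$ enlarges the range of $\rho$ by at most $\la/B$, and it replaces $\delta$ by $(1+C/B)\delta$. The mass of $\mathsf{k}$ outside $\Box(\delta,B^{2})$ is $O(1/B)$. So \eqref{eq:assign} gives, for $z$ as in \eqref{it:step3},
\begin{equation}\label{eq:cut}
|\Ra G(z)-\Ra(b_{I'}G)(z)|\lesssim1/B.
\end{equation}

Let $\chi$ be a real Schwartz function on $\Rn$ with $\|\chi\|_{2}=1$, adapted to the ball of radius $\ell'$, such that $\chi$ and $\chi^{2}$ have spectrum in the ball of radius $1/\ell'$. Note that $1/\ell'=\la\delta^{2}B^{3}\leq\la\delta/B$. Take $r:=(B-3)\delta$, let $t'$ be the center of $I'$, and define
\[
\M_{I'}F(\w,w):=\int_{\Rn}\chi(w-w_{0})^{2}\A^{t'}_{w_{0}}(b_{I'}F)(\w,w)\ud w_{0}.
\]
This is clearly a contraction on $L^{\infty}$. By Lemma \ref{lem:frozen} \eqref{it:fr1}, for $t\in I'$ one has
\[
|\M_{I'}G-\A^{t}(b_{I'}G)|\lesssim\la r^{2}\ell'\leq1/B.
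\]
Together with \eqref{eq:exact} and \eqref{eq:cut}, this proves \eqref{it:step3}.

\emph{Step 3: proof of \eqref{it:step1}.} Apply Lemma \ref{lem:frozen} \eqref{it:fr2} with $\eta=\delta/B$. It shows that $|\xi|\leq(r+\delta+C\delta/B)\rho\leq\delta'\rho$ on the spectrum of $\M_{I'}F$. The statements about $\rho$ and $\w$ are clear. By Jensen's inequality and the same lemma,
\begin{align*}
&\|\M_{I'}F\|_{2}^{2}\leq\iint\|\chi(\cdot-w_{0})\A^{t'}_{w_{0}}(b_{I'}F)(\w,\cdot)\|_{2}^{2}\ud w_{0}\ud\w\\
&\leq\frac{1+C/B}{B^{d}}\fint_{|h|\leq r}\iiint\chi(w')^{2}\big|(b_{I'}F)(\w+h,S_{h}w'+Y(w_{0}))\big|^{2}\ud w_{0}\ud w'\ud\w\ud h,
\end{align*}
where $Y(w_{0}):=S_{h}w_{0}+\Psi(\w,w_{0},t',h)$. By \eqref{eq:transition}, the derivative of $Y$ is $\Id+O(r)$, and $r\leq1/B$. So $Y$ is a diffeomorphism with Jacobian $1+O(1/B)$, and
\[
\|\M_{I'}F\|_{2}^{2}\leq(1+C/B)B^{-d}\|b_{I'}F\|_{2}^{2}.
\]
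Since $\sum_{I'}b_{I'}^{2}\leq1$, this yields \eqref{eq:Bessel}.

\emph{Step 4: proof of \eqref{it:step2}.} For $L\leq B$ the required bound follows from $|\M_{I'}G|\leq1$ and \eqref{eq:slow}. Let $B\leq L\leq X(\delta')^{1/2}$. Then $L/B\leq X^{1/2}$ and $L\delta'\leq1/B$. The latter means that $\Box(\delta',L)$ has diameter $O(\ell')$. So $\int\sup_{w}\chi(w-w_{0})^{2}\ud w_{0}\lesssim1$, where $w$ ranges over any translate of this box. Minkowski's inequality and Lemma \ref{lem:frozen} \eqref{it:fr3} give
\[
\|\M_{I'}G\|_{\delta',L}\lesssim\sup_{w_{0}}\|\A^{t'}_{w_{0}}(b_{I'}G)\|_{\delta',L}\lesssim B^{-1/2}\|G\|_{\delta',L}.
\]
Since $\Box(\delta,L/B)\subseteq\Box(\delta',L)$ and $G$ is $\delta$-sparse, the right-hand side is $O(B^{3/4}L^{-1/4})$. By \eqref{eq:slow}, this is at most $B(\delta')L^{-1/4}$ for large $X$.
\end{proof}

\subsection{The intermediate scales}

From now on, $K$ is a sufficiently large number, and
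\[
X_{0}:=K^{1/\gamma},\qquad\delta_{0}:=X_{0}\la^{-1/2},\qquad\ell_{0}:=(\la\delta_{0}^{2})^{-1}=X_{0}^{-2}.
\]
We fix $\veps>0$, and we let $\veps_{0}$ be so small that Proposition \ref{prop:decouple} applies.

\begin{proposition}\label{prop:middle}
Suppose that $\delta_{0}\leq1/X_{0}$. Let $G\in\G(\la,\delta_{0}/2)$ be $\delta_{0}$-sparse and vanish for $|\w|>1$. Then, for each interval $I$ of length $\ell_{0}$,
\[
\int_{\Rn\times I}\big(|\Ra G|-C/K\big)_{+}^{\pc}\lesssim_{\veps}X_{0}^{\veps\pc}\la^{-1}\delta_{0}^{d}\|G\|_{\pc}^{\pc}.
\]
\end{proposition}
\begin{proof}
Define recursively $B_{j}:=B(\delta_{j})$, $\delta_{j+1}:=B_{j}\delta_{j}$ and $\ell_{j+1}:=(\la\delta_{j+1}^{2}B_{j})^{-1}$. Stop at the first index $J$ with $\delta_{J}>1/X_{0}$. For $j<J$ one has $X(\delta_{j})\geq X_{0}$ and $\delta_{j+1}\geq2\delta_{j}$. Hence
\begin{equation}\label{eq:summable}
\sum_{j<J}B_{j}^{-1}\lesssim\sum_{j<J}\big((\la^{1/2}\delta_{j})^{-\gamma}+\delta_{j}^{\gamma}\big)\lesssim1/K.
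\end{equation}
Also, $\sum_{j\leq J}\delta_{j}\leq2\delta_{J-1}^{1-\gamma}\leq1$. Put $B_{-1}:=1$. By \eqref{eq:slow}, $\la\delta_{j}^{2}\ell_{j}=1/B_{j-1}\in[B_{j}^{-2},1]$, and $\ell_{j}/\ell_{j+1}=B_{j}^{3}/B_{j-1}$ is an integer.

Let $\mathcal{I}_{j}$ be the partition of $I$ into intervals of length $\ell_{j}$. Apply Proposition \ref{prop:step} to $G$ on $I$, then to each $\M_{I'}G$ on $I'\in\mathcal{I}_{1}$, and so on. By \eqref{eq:summable}, the range of $\rho$ grows by $O(\la/K)$ in total, so one value of $A$ serves for all the steps. The support stays within $|\w|\leq2$. For $I'\in\mathcal{I}_{J}$, let $\mathcal{T}_{I'}$ be the composition of the $J$ operators that lead to $I'$.

The linear map $F\mapsto(\mathcal{T}_{I'}\Pi^{\la,\delta_{0}}F)_{I'\in\mathcal{I}_{J}}$, acting on functions supported in $|\w|\leq1$, has norm $O(1)$ from $L^{\infty}$ to $\ell^{\infty}(L^{\infty})$. By \eqref{eq:Bessel} and \eqref{eq:summable}, it has norm $O((\delta_{0}/\delta_{J})^{d/2})$ from $L^{2}$ to $\ell^{2}(L^{2})$. Interpolation gives
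\[
\delta_{J}^{d}\sum_{I'\in\mathcal{I}_{J}}\|\mathcal{T}_{I'}G\|_{\pc}^{\pc}\lesssim\delta_{0}^{d}\|G\|_{\pc}^{\pc}.
\]

Let $I^{\circ}$ be the set of $t\in I$ which, for each $j<J$, have distance at least $\ell_{j+1}/B_{j}$ from the endpoints of the intervals in $\mathcal{I}_{j+1}$. By \eqref{eq:summable}, $|I^{\circ}|\geq\ell_{0}/2$. By Proposition \ref{prop:step} \eqref{it:step3} and \eqref{eq:summable}, $|\Ra G-\Ra\mathcal{T}_{I'}G|\leq C/K$ on $\Rn\times(I'\cap I^{\circ})$. Now \eqref{eq:bottom} yields
\[
\int_{\Rn\times I^{\circ}}\big(|\Ra G|-C/K\big)_{+}^{\pc}\leq\sum_{I'\in\mathcal{I}_{J}}\|\Ra\mathcal{T}_{I'}G\|_{L^{\pc}(\Rn\times I')}^{\pc}\lesssim_{\veps}X_{0}^{\veps\pc}\la^{-1}\delta_{0}^{d}\|G\|_{\pc}^{\pc}.
\]
The hypotheses on $G$ do not involve $I$, so the same bound holds with $I^{\circ}$ replaced by $(I+t')^{\circ}=I^{\circ}+t'$. Average over $|t'|\leq\ell_{0}$. Each $t\in I$ lies in $I^{\circ}+t'$ for at least a quarter of these $t'$, which proves the proposition.
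\end{proof}

\subsection{The estimate at a single frequency}

\begin{proposition}\label{prop:supersingle}
Let $\pc<p<\infty$, and let $\veps_{0}$ be sufficiently small. For $\la\geq1$ set $\mathcal{S}_{\la}F:=\beta(t)\Ra(\Pi^{\la,\la^{-1/2}}F)$. Then
\[
\|\mathcal{S}_{\la}F\|_{p}^{p}\lesssim\la^{-1-d/2}\|F\|_{p}^{p}\qquad(F\in L^{p}(\Omega\times\Rn)).
\]
\end{proposition}
\begin{proof}
Let $G\in\G(\la,\la^{-1/2})$ vanish for $\w\notin\Omega$, with $|G|\leq1$. We claim that, for all large $K$,
\begin{equation}\label{eq:level}
\int_{\R^{n+1}}\big(|\beta\Ra G|-C/K\big)_{+}^{\pc}\lesssim_{\veps}X_{0}^{2\veps\pc}\la^{-1-d/2}\|G\|_{\pc}^{\pc}.
\end{equation}
This suffices. Indeed, $\mathcal{S}_{\la}$ is bounded on $L^{\infty}$, and \eqref{eq:level} gives
\[
|\{|\mathcal{S}_{\la}\ind_{E}|>C/K\}|\lesssim K^{p_{1}}\la^{-1-d/2}|E|,\qquad p_{1}:=\pc(1+2\veps/\gamma).
\]
So $\mathcal{S}_{\la}$ is of restricted weak type $(p_{1},p_{1})$. Choose $\veps$ with $p_{1}<p$ and apply the Marcinkiewicz theorem.

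If $\la\leq X_{0}^{4}$, then \eqref{eq:level} follows from \eqref{eq:decouple} with $\tau=\Omega$. So suppose that $\la>X_{0}^{4}$, that is, $\delta_{0}<1/X_{0}$. Take $r:=c\delta_{0}$ for a small constant $c$, and set
\[
U(\w,w,t):=\beta(t)\A^{t}G(\w,w).
\]
By \eqref{eq:exact}, $\Ra U=\beta\Ra G$. By \eqref{eq:exact}, \eqref{eq:decouple} and \eqref{eq:numerology},
\begin{equation}\label{eq:top}
\|U\|_{\pc}^{\pc}\lesssim_{\veps}X_{0}^{\veps\pc-d-2}\|G\|_{\pc}^{\pc}.
\end{equation}
Moreover, $|U|\lesssim1$, and Lemma \ref{lem:frozen} \eqref{it:fr3} gives $\|U(\cdot,\cdot,t)\|_{\delta_{0},L}\lesssim L^{-1/2}$ for all $t$ and $1\leq L\leq X_{0}^{1/2}$.

For each $\w$, rescale $\w+[-r,r]^{d}$ to $\Omega$ and apply Lemma \ref{lem:localize} with $p=\infty$. We obtain a function $V\in\G^{+}(\la,Cr)$, which is the convolution of $U$ in $(w,t)$ with a kernel of bounded $L^{1}$ norm, such that $|U-V|\lesssim(\la r^{2})^{-1}\lesssim1/K$. The bounds for $U$ pass to $V$. If $c$ is small, then the functions $V_{i}:=V(\cdot,\cdot,i\ell_{0})$, $i\in\Z$, belong to $\G(\la,\delta_{0}/2)$, and $V_{i}/C$ is $\delta_{0}$-sparse. Also, $|\theta|\leq1/\ell_{0}$ on the spectrum of $V$. By the sampling theorem and the Plancherel--P\'olya inequality, there is a fixed Schwartz function $\mathsf{b}$ such that
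\[
\Ra V(x,t)=\sum_{i}\mathsf{b}(t/\ell_{0}-i)\Ra V_{i}(x,t),\qquad\sum_{i}\|V_{i}\|_{\pc}^{\pc}\lesssim X_{0}^{2}\|V\|_{\pc}^{\pc}.
\]
Since $\sum_{i}|\mathsf{b}(t/\ell_{0}-i)|\lesssim1$, Jensen's inequality shows that for each $C'$ there is a $C$ with
\[
\big(|\beta\Ra G|-C/K\big)_{+}^{\pc}\lesssim\sum_{i}|\mathsf{b}(t/\ell_{0}-i)|\big(|\Ra V_{i}|-C'/K\big)_{+}^{\pc}.
\]
Integrate, and apply Proposition \ref{prop:middle} to each $V_{i}$ on each interval of length $\ell_{0}$. By \eqref{eq:top}, the left-hand side of \eqref{eq:level} is
\[
\lesssim_{\veps}X_{0}^{\veps\pc}\la^{-1}\delta_{0}^{d}\sum_{i}\|V_{i}\|_{\pc}^{\pc}\lesssim_{\veps}X_{0}^{2\veps\pc}\la^{-1}(\delta_{0}/X_{0})^{d}\|G\|_{\pc}^{\pc}.
\]
This is \eqref{eq:level}.
\end{proof}

\subsection{Summing over frequencies}

\begin{proof}[Proof of Theorem \ref{thm:model} \eqref{it:super}]
Set $u_{k}:=\beta\Ra G_{k}=\mathcal{S}_{2^{k}}G_{k}$, $a_{k}:=2^{-k(1+d/2)/p}\|G_{k}\|_{p}$ and $W_{j}(z):=2^{j(n+1)}(1+2^{j}|z|)^{-n-2}$. We first show that
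\begin{equation}\label{eq:meangain}
\||u_{k}|*W_{k-l}\|_{p}\lesssim2^{-cl}a_{k}\qquad(0\leq l\leq k).
\end{equation}
Let $\la=2^{k}$, $G\in\G(\la,\la^{-1/2})$, $r:=2^{-l/4}$ and $L:=2^{l/8}$. By Lemma \ref{lem:frozen} \eqref{it:fr3}, $\|\A^{t}G\|_{r,L}\lesssim2^{-l/16}\|G\|_{\infty}$ for each $t$. The box $\Box(r,L)$ has diameter $O(2^{l-k})$. So \eqref{eq:exact} shows that the mean of $|\Ra G|$ over any cube of side $2^{l-k}$ is $O(2^{-l/16}\|G\|_{\infty})$. The sublinear map $F\mapsto|\mathcal{S}_{\la}F|*W_{k-l}$ thus has norm $O(2^{-l/16})$ on $L^{\infty}$. Interpolating with Proposition \ref{prop:supersingle} at an exponent in $(\pc,p)$, we obtain \eqref{eq:meangain}.

Let $\E_{j}$ be the conditional expectation with respect to the dyadic cubes of side $2^{-j}$ in $\R^{n+1}$. Set $F_{k}:=\E_{k}(|u_{k}|*W_{k})$ and $F:=\sum_{k}F_{k}$. By Lemma \ref{lem:localize} with $\tau=\Omega$, one has $|u_{k}|\lesssim F_{k}$ up to an error of $L^{p}$ norm $O(2^{-k}a_{k})$. It therefore suffices to estimate $F$. Put
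\[
F^{*}:=\sum_{l\geq0}\sup_{k\geq l}\E_{k-l}F_{k}.
\]
On a dyadic cube of side $2^{-j}\leq1$, the $F_{k}$ with $k\leq j$ are constant. So the mean oscillation of $F$ there is at most $2\sum_{k>j}\E_{j}F_{k}\leq2F^{*}$. On a larger cube it is at most twice the mean of $\E_{0}F\leq F^{*}$. Also, $\E_{j}F_{k}\lesssim|u_{k}|*W_{j}$ for $j\leq k$. The Fefferman--Stein sharp function theorem, the maximal theorem and \eqref{eq:meangain} now give
\[
\|F\|_{p}\lesssim\|F^{*}\|_{p}\leq\sum_{l\geq0}\Big(\sum_{k\geq l}\|\E_{k-l}F_{k}\|_{p}^{p}\Big)^{1/p}\lesssim\Big(\sum_{k}a_{k}^{p}\Big)^{1/p}.\qedhere
\]
\end{proof}

\section{Local smoothing}\label{sec:localsmooth}

In this section we derive the theorems of the introduction from Theorem \ref{thm:model}. From here on, $|\cdot|$ is the Euclidean norm and $\hat{\eta}:=\eta/|\eta|$.

We recall what we need from \cite[Section 2.1]{LRSY}. For $1<p<\infty$, the $\HT^{s,p}_{FIO}(\Rn)$ norm of $f$ is the sum of a low-frequency term and
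\[
\Big(\int_{S^{n-1}}\|\ph_{\nu}(D)f\|_{W^{s,p}(\Rn)}^{p}\ud\nu\Big)^{1/p}.
\]
Here $\ph_{\nu}$ is supported where $|\eta|\geq1/8$ and $|\hat{\eta}-\nu|\leq2|\eta|^{-1/2}$, and it satisfies $|\partial^{\alpha}\ph_{\nu}(\eta)|\lesssim|\eta|^{d/4-|\alpha|/2}$. There is a symbol $\mathsf{m}\in S^{d/4}(\Rn)$ such that
\begin{equation}\label{eq:reproduce}
f=\int_{S^{n-1}}\mathsf{m}(D)\ph_{\nu}(D)f\ud\nu
\end{equation}
if $f$ has spectrum in $\{|\eta|\geq1/2\}$. On a manifold, the spaces are defined through geodesic charts and a partition of unity.

\begin{proof}[Proof of Theorem \ref{thm:FIO}]
\emph{Step 1: standard form.} The proof of \cite[Theorem 5.7]{LRSY} begins by passing to local coordinates, composing with Bessel potentials and applying \cite[Lemma A.2]{LRSY}. These reductions do not use that $\veps>0$, and they preserve definiteness. They leave us to prove
\begin{equation}\label{eq:goal}
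\|Tf\|_{L^{p}(\R^{n+1})}\lesssim\|f\|_{\HT^{s_{*}(p),p}_{FIO}(\Rn)}\quad\text{for}\quad Tf(z)=\int_{\Rn}e^{i\Phi(z,\eta)}a(z,\eta)\widehat{f}(\eta)\ud\eta.
\end{equation}
Here $a\in S^{0}$ has compact support in $z$, and $\Phi$ is homogeneous of degree one in $\eta$. Near the support of $a$, the matrix $\partial^{2}_{z\eta}\Phi$ has rank $n$, and the cones $\eta\mapsto\partial_{z}\Phi(z,\eta)$ have $n-1$ nonzero principal curvatures. By density, we may take $f$ to be a Schwartz function with compact spectrum. Bounded frequencies contribute a smoothing operator. By compactness and a rotation, it suffices to treat $a$ supported in a conic neighborhood of one point $(z_{0},e_{1})$, and we are free to choose this neighborhood.

\emph{Step 2: normalizing the phase.} Complete $x:=\partial_{\eta}\Phi(z,e_{1})-\partial_{\eta}\Phi(z_{0},e_{1})$ to local coordinates $(x,t)$ centered at $z_{0}$. By Euler's identity,
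\[
\phi^{\flat}(z,\w):=\Phi(z,(1,\w))-\Phi(z_{0},(1,\w))=x_{0}+x'\cdot\w+O(|z||\w|^{2}).
\]
The matrix $\partial_{t}\partial_{\w}^{2}\phi^{\flat}(0,0)$ represents the second fundamental form of the cone, transversally to its generator. So there is an invertible matrix $E$ such that the substitution $(x',\w)\to(E^{-\mathsf{T}}x',E\w)$ turns it into a diagonal matrix $H$ with entries $\pm1$. In the definite case $H=\Id$, after reversing $t$ if necessary. Having made this substitution, set
\[
\phi(z,\w):=\veps_{0}^{-3}\phi^{\flat}(\veps_{0}^{3}x_{0},\veps_{0}^{2}x',\veps_{0}t,\veps_{0}\w).
\]
By Taylor's formula, on $[-2,2]^{2n}$ this has the form \eqref{eq:phase}, with $\phi_{1}$ bounded in $C^{\infty}$ as $\veps_{0}\to0$. Multiply $\phi_{1}$ by a cutoff which equals $1$ on $[-1,1]^{2n}$, and fix a power of two $\veps_{0}$ for which Theorem \ref{thm:model} holds.

For $\w\in\Omega$, let $\nu=\nu(\w)$ be the unit vector in the direction of $(1,\veps_{0}E\w)$. In the rescaled coordinates, for $z\in[-1,1]^{n+1}$, one has $\partial_{\eta}\Phi(z,\nu)=Y_{\w}(w_{\w}(z))$. Here $Y_{\w}$ is the affine bijection given by
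\[
Y_{\w}(y,v)\cdot\eta=\partial_{\eta}\Phi(z_{0},\nu)\cdot\eta+\veps_{0}^{3}\eta_{1}y+\veps_{0}^{2}(E^{-1}\eta'-\veps_{0}\eta_{1}\w)\cdot v.
\]
Let $f_{k,\nu}:=P_{k}\ph_{\nu}(D)f$ and $\la_{k}:=\veps_{0}^{3}2^{k}$. On the spectrum of $f_{k,\nu}\circ Y_{\w}$ one then has $\la_{k}/4\leq\rho\leq4\la_{k}$ and $|\xi|\leq C\veps_{0}^{1/2}\la_{k}^{-1/2}\rho$. We take $\veps_{0}$ so small that $C\veps_{0}^{1/2}\leq1/2$. From now on constants may depend on $\veps_{0}$. We may assume that $a$ is supported where $z\in[-1,1]^{n+1}$, $\hat{\eta}\in\nu(\Omega/2)$ and $|\eta|$ is large.

\emph{Step 3: passing to the model operator.} By \eqref{eq:reproduce},
\[
Tf(z)=\sum_{k}2^{kd/4}\int_{\Omega}\int_{\Rn}e^{i\partial_{\eta}\Phi(z,\nu)\cdot\eta}b_{k,\w}(z,\eta)\widehat{f_{k,\nu}}(\eta)\ud\eta\ud\w,
\]
where only large $k$ occur. The symbol $b_{k,\w}$ is the product of
\[
e^{i(\Phi(z,\eta)-\partial_{\eta}\Phi(z,\nu)\cdot\eta)}a(z,\eta)2^{-kd/4}\mathsf{m}(\eta),
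\]
the Jacobian of $\w\mapsto\nu$, and a bump function which equals $1$ on the spectrum of $f_{k,\nu}$. By the estimates of Seeger, Sogge and Stein (see \cite[Section IX.4]{Stein}), $b_{k,\w}$ and each of its $z$-derivatives is uniformly a bump function in $\eta$, adapted to a box with side $2^{k}$ in the direction $\nu$ and $2^{k/2}$ in the other directions. Fourier inversion in $z$ gives
\[
b_{k,\w}(z,\eta)=\int_{\R^{n+1}}e^{iz\cdot\zeta}(1+|\zeta|)^{-n-2}b^{\zeta}_{k,\w}(\eta)\ud\zeta,
\]
where the $b^{\zeta}_{k,\w}$ are such bump functions, uniformly in $\zeta$. For $\w\in\Omega$ set
\[
G^{\zeta}_{k}(\w,w):=2^{kd/4}(b^{\zeta}_{k,\w}(D)f_{k,\nu})(Y_{\w}(w)).
\]
Then $G_{k}^{\zeta}\in\G(\la_{k},\la_{k}^{-1/2}/2)$, and $\|Tf\|_{p}\lesssim\sup_{\zeta}\|\beta\sum_{k}\Ra G^{\zeta}_{k}\|_{p}$.

For $p>\pc$ one has $s_{*}(p)-d/4=-(1+d/2)/p$ and $\ell^{2}\subseteq\ell^{p}$. So in both ranges, Theorem \ref{thm:model} yields
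\[
\|Tf\|_{p}^{p}\lesssim\sup_{\zeta}\int_{\Omega}\Big\|\Big(\sum_{k}2^{2ks_{*}(p)}|b^{\zeta}_{k,\w}(D)f_{k,\nu}|^{2}\Big)^{1/2}\Big\|_{p}^{p}\ud\w.
\]
For fixed $\w$, the operators $b^{\zeta}_{k,\w}(D)$ are dominated by the strong maximal function with respect to an orthonormal basis containing $\nu$. The vector-valued maximal inequality and Littlewood--Paley theory thus bound the integrand by a multiple of $\|\ph_{\nu}(D)f\|_{W^{s_{*}(p),p}(\Rn)}^{p}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
After a smooth cutoff in time, $u=T_{0}u_{0}+T_{1}u_{1}$ with compactly supported $T_{j}\in I^{-j-1/4}(M,M\times\R;\Ca)$, where $\Ca$ satisfies the cinematic curvature condition (see \cite[Section 6.1]{LRSY}). The associated cones are the light cones $\theta^{2}=|\xi|_{g}^{2}$, so $\Ca$ is definite. Apply Theorem \ref{thm:FIO} with $s=0$ and $m=-j$.
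\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

By \cite[Theorem 7.5]{LRSY}, the index $s_{*}(p)$ cannot be lowered on any manifold. In this section we show that Theorem \ref{thm:wave} does not extend to $p=\pc$. The example is Bourgain's example for the periodic Schr\"odinger equation \cite{Bourgain93}, placed on a parabolic section of the light cone. We do not know whether the estimate at $\pc$ fails on every manifold.

\begin{proposition}\label{prop:torus}
Let $n\geq2$ and $M=\Rn/(2\pi\Z)^{n}$. Then, for $p=\pc$ and each $t_{0}>0$, the inequality \eqref{eq:LRSY} is false with $\veps=0$.
\end{proposition}
\begin{proof}
Let $R$ be a large integer. For $j\in\{1,\ldots,R\}^{d}$ set $\eta_{j}:=(R^{2}-|j|^{2},2Rj)\in\Z^{n}$, so that $|\eta_{j}|=R^{2}+|j|^{2}$. Consider the solution
\[
u(x,t):=\sum_{j}e^{i(x\cdot\eta_{j}+t|\eta_{j}|)}.
\]
For $\chi\in C^{\infty}_{c}(\Rn)$, the properties of $\ph_{\nu}$ give
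\[
\|\ph_{\nu}(D)(\chi e^{ix\cdot\eta_{j}})\|_{W^{s,\pc}(\Rn)}\lesssim R^{2s+d/2}(1+R|\nu-\hat{\eta}_{j}|)^{-n}\qquad(s\in\{0,-1\}).
\]
The directions $\hat{\eta}_{j}$ are $c/R$-separated, being the stereographic images of the points $j/R$. The low-frequency terms decay rapidly in $R$. Hence
\begin{equation}\label{eq:data}
\|u_{0}\|_{\HT^{0,\pc}_{FIO}(M)}+\|u_{1}\|_{\HT^{-1,\pc}_{FIO}(M)}\lesssim R^{d/2}.
\end{equation}

Let $S(y,\theta):=\sum_{l=1}^{R}e^{2\pi i(yl+\theta l^{2})}$. The sum defining $u$ factors, and a change of variables gives, for each $t$,
\[
\|u(t)\|_{L^{\pc}(M)}^{\pc}\eqsim\int_{0}^{1}\Big(\int_{0}^{1}|S(y,\theta)|^{\pc}\ud y\Big)^{d}\ud\theta.
\]
Let $q\leq R^{1/4}$ be odd, let $a$ be coprime to $q$, and let $b\in\Z$. The corresponding complete Gauss sum has modulus $q^{1/2}$. Summation by parts then shows that $|S(y,\theta)|\gtrsim Rq^{-1/2}$ if $|y-b/q|\leq c/R$ and $|\theta-a/q|\leq c/R^{2}$. These sets are disjoint. Using \eqref{eq:numerology}, and writing $\phi_{E}$ for Euler's function, we get
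\[
\|u(t)\|_{L^{\pc}(M)}^{\pc}\gtrsim\sum_{q}\frac{\phi_{E}(q)}{R^{2}}\Big(\frac qR\Big)^{d}\Big(\frac{R^{2}}{q}\Big)^{d+2}=R^{d\pc/2}\sum_{q}\frac{\phi_{E}(q)}{q^{2}}\gtrsim R^{d\pc/2}\log R.
\]
Compare this with \eqref{eq:data} and let $R\to\infty$.
\end{proof}

\end{document}
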